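\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}{Open Question}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Cutoff for the KMP model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove total variation cutoff, with an explicit Gaussian profile, for the Kipnis--Marchioro--Presutti model on tori and boxes of any dimension and on the hypercube. The result holds for every Beta redistribution parameter $\alpha>0$, and on every sequence of weighted graphs with $n$ vertices and spectral gap $\lambda$ on which one random walk mixes in $L^2$ in time $o(\lambda^{-1}\log n)$. On lattices, cutoff was known for the segment with $\alpha\ge1$. The proof rests on an estimate for the two-point correlations of a dual process, which Duhamel's principle reduces to the local time of two independent walks on the diagonal. An exact change of variables on the simplex turns this estimate into a total variation bound. We also obtain cutoff for Kac's walk with local rotations, and a mixing time bound of order $\lambda^{-1}\log n$ on every weighted graph.
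\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem for conservative interacting systems is to locate the time at which they reach equilibrium, and to decide whether they do so abruptly, a behaviour known as \emph{cutoff}. The slowest mode of the heat equation usually gives a lower bound which is believed to be sharp \cite{Wilson}. The matching upper bound is much harder, since total variation is sensitive to correlations of all orders. For the symmetric exclusion process the limit profile on the circle was found in \cite{Lacoin}, and higher dimensional tori were treated only recently \cite{Chen,HKS}.

Here we study the energy exchange model of Kipnis, Marchioro and Presutti \cite{KMP}, or KMP model, without heat baths. Each vertex of a graph carries a nonnegative energy. When the clock of an edge rings, its endpoints pool their energies and split the sum according to a $\mathrm{Beta}(\alpha,\alpha)$ variable. For $\alpha=1$ this is the Gibbs sampler for the uniform measure on the simplex. For $\alpha=1/2$ it describes the squared coordinates of Kac's walk on the sphere. The state space is continuous, all the energy may sit at one vertex, and the negative dependence of the exclusion process is lost.

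The order of the mixing time was found by Randall and Winkler \cite{RW} on the segment and by Smith \cite{Smith14} on the complete graph. See \cite{Smith13} for bounds on Cayley graphs and \cite{PS} for Kac's walk on the complete graph. On general graphs the spectral gap is comparable to that of one random walk \cite{KQS}, and on the complete graph there is cutoff in a Wasserstein distance \cite{CQS}. The closest work is that of Caputo, Labb\'e and Lacoin \cite{CLL}, who proved total variation cutoff on the segment for $\alpha\ge1$. Their argument uses the order structure of the segment and the log-concavity of the Beta density. To our knowledge, total variation cutoff was open on every lattice of dimension $d\ge2$ and on the hypercube, and the limit profile was not known even on the segment.

Our main theorem settles these questions for all $\alpha>0$. It assumes only that a single random walk mixes much faster than the generic spectral bound $\lambda^{-1}\log n$. No symmetry and no bound on the degrees is required. Expanders and complete graphs do not satisfy this assumption. For them, as for any weighted graph, we prove an upper bound of order $\lambda^{-1}\log n$. We now describe the method, following the order of the paper.

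Section~\ref{s2} contains the statements. They involve the \emph{hidden process}, which averages values along the edges instead of splitting them. Its connection with the KMP model is due to De Masi, Ferrari and Gabrielli \cite{DFG}, see also \cite{GRT,KQS}.

Sections~\ref{s3} and~\ref{s4} estimate the correlations of the hidden process. The idea comes from the work of Erhard, Franco, Gon\c calves, Neumann and Tavares \cite{EFGNT} on the exclusion process with a slow bond: the covariance solves a discrete heat equation with a source near the diagonal, so Duhamel's principle bounds it by local times of a pair of walks. In \cite{EFGNT} the source is the squared gradient of the mean profile, which can be estimated beforehand. Here it is the mean squared gradient of the random field itself. We close the equation with an energy inequality of the type used in \cite{AL,KQS} and an absorption argument in the spirit of Khas'minskii's lemma. Related estimates for the averaging process on the torus are in \cite{Sau}.

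In Section~\ref{s5} we pass from two-point estimates to total variation, which is the main new step. Given the hidden process, the configuration at time $t$ is the image of an equilibrium configuration under the gradient of an explicit convex function. This holds for every deterministic initial state, and the Jacobian can be bounded using second moments only. The representation comes from a time reversal, similar to the one for walks in Dirichlet environments \cite{Sabot}.

\section{Statement of results}\label{s2}

\subsection{The model}
A \emph{network} is a set $V$ of $n\ge2$ vertices with symmetric rates $c(y,z)\ge0$, $c(y,y)=0$, such that the graph $\{c>0\}$ is connected. We fix $\alpha>0$ and let
\[
\Omega=\Big\{\eta\in[0,1]^V:\ \sum_{y}\eta(y)=1\Big\}.
\]
Each pair $\{y,z\}$ has an independent Poisson clock of rate $c(y,z)$, and each ring has an independent mark $U$ of law $\mathrm{Beta}(\alpha,\alpha)$. To such a ring we associate the stochastic matrix whose rows $y$ and $z$ both equal $U\delta_y+(1-U)\delta_z$, and whose other rows are those of the identity. Let $K_1,\dots,K_J$ be the matrices of the rings in $[0,t]$, in chronological order. The KMP model started from the row vector $\eta\in\Omega$ is
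\[
\eta_t=\eta M_t,\qquad M_t=K_1\cdots K_J .
\]
Its invariant measure $\pi$ is the Dirichlet law, with density proportional to $\prod_y\eta(y)^{\alpha-1}$. We write
\[
\dd_\eta(t)=\big\|\Pb(\eta_t\in\cdot)-\pi\big\|_{\rm TV},\qquad \dd(t)=\sup_{\eta\in\Omega}\dd_\eta(t).
\]
Both functions are nonincreasing.

The symbols $\ip\cdot\cdot$ and $\|\cdot\|$ refer to the counting measure on $V$, and $\bar f=f-\frac1n\sum_yf(y)$. Products and quotients of vectors are taken coordinatewise. We write $a_+$ and $a_-$ for the positive and negative parts of $a$. Constants $C$ may change from line to line. They depend only on $\alpha$, and on the parameter $r$ once it is fixed.

\subsection{The underlying random walk}
Let
\[
\Delta f(y)=\frac12\sum_zc(y,z)\big(f(z)-f(y)\big),\qquad P_t=e^{t\Delta},\qquad \bar P_tf=\overline{P_tf}.
\]
Denote by $p_t(x,y)$ the entries of $P_t$ and by $\lambda$ the smallest positive eigenvalue of $-\Delta$. Put
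\[
u_x(t)=\|\bar P_t\delta_x\|^2=p_{2t}(x,x)-\frac1n,\qquad u(t)=\max_xu_x(t).
\]
The function $u$ decreases continuously from $1-1/n$ to $0$. Define $\tau$ and $t_*$ by
\[
u(\tau)=n^{-1},\qquad u(t_*)=n^{-2}.
\]
Thus $\tau$ is the $L^2$ mixing time of the walk. We consider sequences of networks, omitting the index, such that
\begin{equation}\label{hyp}
n\to\infty\qquad\text{and}\qquad\frac{\lambda\tau}{\log n}\to0 .
\end{equation}

\subsection{The hidden process and its correlations}
For $x\in V$, the hidden process is the column vector
\[
\zeta^x_t=K_J\cdots K_1\delta_x .
\]
At a ring of $\{y,z\}$, both $\zeta(y)$ and $\zeta(z)$ are replaced by $U\zeta(y)+(1-U)\zeta(z)$. The total $Z_t^x=\sum_y\zeta_t^x(y)$ is positive, but it is not conserved. For $s\le t$ let
\[
v_x(t)=\E\|\bar\zeta^x_t\|^2,\qquad w_x(s,t)=\E\|\bar\zeta^x_t-\bar P_{t-s}\zeta^x_s\|^2 .
\]
The first result shows that these two-point quantities control total variation.

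\begin{theorem}[General upper bound]\label{thm:general}
On every network and for all $t\ge0$,
\[
\dd(t)\le Cn\max_x\sqrt{v_x(t)}\le Cn\exp\Big\{-\frac{\alpha\lambda t}{2\alpha+1}\Big\}.
\]
\end{theorem}

The second one shows that, under \eqref{hyp}, the hidden process follows the heat equation after a short initial period.

\begin{theorem}[Correlation estimate]\label{thm:corr}
Assume \eqref{hyp} and fix $r\in\R$. Let $I_r=[t_*+\frac{r-1}{\lambda},\,t_*+\frac{r+1}\lambda]$. There is a positive sequence $\eps\to0$ such that, with $s=\sqrt\eps/\lambda$, for all large $n$ and all $x\in V$,
\[
v_x(s)\le C\sqrt\eps,\qquad \sup_{t\in I_r}n^2v_x(t)\le C,\qquad \lambda\int_{I_r}n^2w_x(s,t)\,dt\le C\sqrt\eps .
\]
\end{theorem}

\subsection{Cutoff and limit profile}
Our main result is the following, where $\erf(a)=\frac2{\sqrt\pi}\int_0^ae^{-b^2}db$.

\begin{theorem}[Cutoff]\label{thm:main}
Assume \eqref{hyp}. Then $t_*=(1+o(1))\frac{\log n}{2\lambda}$ and, for every $r\in\R$,
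\[
\lim_{n\to\infty}\dd\Big(t_*+\frac r\lambda\Big)=\erf\Big(\sqrt{\frac\alpha8}\;e^{-r}\Big).
\]
In particular, there is cutoff at time $\frac{\log n}{2\lambda}$, with a window of order $1/\lambda$.
\end{theorem}

Let us give some examples. In the first three, $c=1$ on the edges.

\smallskip
\emph{Tori.} On $(\mathbb Z/N\mathbb Z)^d$, with $d\ge1$ fixed, $\lambda=1-\cos(2\pi/N)$ and
\[
nu(t)=\Big(\sum_{k=0}^{N-1}e^{-2t(1-\cos(2\pi k/N))}\Big)^d-1 .
\]
Hence $\tau=O(1/\lambda)$, and $nu(t)\sim2de^{-2\lambda t}$ when $\lambda t\to\infty$. Therefore
\begin{equation}\label{torus}
t_*=\frac{\log(2dN^d)+o(1)}{2\lambda},
\end{equation}
and cutoff occurs at time $dN^2\log N/(4\pi^2)$.

\smallskip
\emph{Boxes.} On $\{1,\dots,N\}^d$ the cosine basis gives \eqref{torus} again, with $\lambda=1-\cos(\pi/N)$. For $d=1$ we recover the time $N^2\log N/\pi^2$ of \cite{CLL}, now for all $\alpha>0$ and with the profile.

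\smallskip
\emph{The hypercube.} On $\{0,1\}^d$ we have $\lambda=1$ and $nu(t)=(1+e^{-2t})^d-1$. As $d\to\infty$, $\tau=O(\log d)$ and $t_*=\frac12\log(d\,2^d)+o(1)$.

\smallskip
\emph{Inhomogeneous media.} Condition \eqref{hyp} holds if $\max_xp_{1/\lambda}(x,x)\le n^{-1+o(1)}$, because $e^{2\lambda t}u(t)$ is nonincreasing. By Nash's inequality \cite{DSC}, this covers nearest-neighbour rates on the torus which are bounded above, and bounded below on the edges of the box. The ring with one arbitrarily slow bond is a special case.

\smallskip
\emph{Kac's walk} on a network is the process on the unit sphere of $\R^V$ in which, at rate $c(y,z)$, the coordinates $y$ and $z$ are rotated by a uniform angle.

\begin{corollary}\label{cor:kac}
Under \eqref{hyp}, the worst-case total variation distance of Kac's walk from the uniform measure at time $t_*+r/\lambda$ converges to $\erf(e^{-r}/4)$.
\end{corollary}

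Some assumption is needed in Theorem~\ref{thm:main}, see Subsection~\ref{ss:comments}. We leave two problems open.

\begin{open}
Does the KMP model have cutoff on bounded degree expanders, and at which time?
\end{open}

\begin{open}
Does an analogue of Theorem~\ref{thm:main} hold for the symmetric inclusion process?
\end{open}

\section{Estimates on local times}\label{s3}

Two independent walks started at $x$ are together at time $t$ with probability $u_x(t)+1/n$. Thus
\begin{equation}\label{sigma}
\sigma(\beta,T)=\beta\int_0^Te^{\beta t}u(t)\,dt
\end{equation}
bounds their expected local time on the diagonal, in excess of its equilibrium value and with an exponential weight. We show that it is small for a weight which almost compensates the decay of $u$ up to time $t_*$.

Multiplying the rates by a constant only changes the unit of time. Hence, whenever \eqref{hyp} is assumed in the proofs, \emph{we take $\lambda=1$}. We write $\ell=\log n$, so that \eqref{hyp} reads $\tau=o(\ell)$.

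\begin{proposition}\label{prop:local}
Assume \eqref{hyp}, fix $r\in\R$ and let $T=t_*+|r|+1$. There are sequences $\eps\to0$ and $\beta\to4$ such that, for large $n$,
\[
\eps\ge1/\ell,\qquad e^{\beta t_*}=\eps n^2,\qquad\sigma(\beta,T)\le C\eps .
\]
\end{proposition}

We first collect the properties of $u$ which are needed here and in Section~\ref{s5}.

\begin{lemma}\label{lem:u}
Assume \eqref{hyp}. The functions $u_x$ and $u$ are log-convex, and
\begin{equation}\label{sup}
\|\bar P_t\delta_x\|_\infty\le u(t/2).
\end{equation}
We have $\ell/2\le t_*\le\ell/2+\tau$ and, uniformly in $\ell/8\le t'\le t$,
\begin{equation}\label{slope}
e^{2(t-t')}\le\frac{u(t')}{u(t)}\le e^{(2+o(1))(t-t')} .
\end{equation}
Finally, if $t=t_*+r+o(1)$, then
\begin{equation}\label{limits}
n^2u(t)\to e^{-2r}\qquad\text{and}\qquad nu(t/2)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By the spectral theorem, $u_x$ is a nonnegative combination of functions $e^{-2\mu t}$ with $\mu\ge1$. So $u_x$ and $u$ are log-convex, and $e^{2t}u(t)$ is nonincreasing. The bound \eqref{sup} is the Cauchy--Schwarz inequality for $p_t(x,y)-1/n=\ip{\bar P_{t/2}\delta_x}{\bar P_{t/2}\delta_y}$. Since $\sum_xu_x(t)=\tr\bar P_{2t}\ge e^{-2t}$, we have
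\begin{equation}\label{twosided}
nu(t)\ge e^{-2t}\quad(t\ge0),\qquad nu(t)\le e^{-2(t-\tau)}\quad(t\ge\tau).
\end{equation}
This gives the bounds on $t_*$.

The concave function $-\log u$ increases by at most $\ell/4$ on $[\tau,\ell/8]$, by the first inequality in \eqref{twosided}. Its slopes to the right of $\ell/8$ are therefore at most $(\ell/4)/(\ell/8-\tau)=2+o(1)$, which proves \eqref{slope}. The two limits in \eqref{limits} follow from \eqref{slope} and \eqref{twosided}, respectively.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Log-convexity gives $u(t)\le e^{-\ell t/\tau}$ on $[0,\tau]$, and $u\le1/n$ afterwards. Hence, for large $n$,
\[
\sigma_0:=\int_0^{\ell/8}e^{5t}u(t)\,dt\le\frac1{\ell/\tau-5}+\ell\,n^{-3/8}\longrightarrow0 .
\]
Put $\eps=\sigma_0+1/\ell$ and define $\beta$ by $e^{\beta t_*}=\eps n^2$. Since $\log\eps=o(\ell)$ and $t_*\sim\ell/2$, we have $\beta\to4$. The interval $[0,\ell/8]$ then contributes at most $5\eps$ to \eqref{sigma}. On $[\ell/8,t_*]$, \eqref{slope} gives
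\[
e^{\beta t}u(t)\le\eps\,e^{-(\beta-3)(t_*-t)},
\]
and on $[t_*,T]$ we have $e^{\beta t}u(t)\le C\eps$. Integrating these bounds proves the claim.
\end{proof}

\section{Estimates on the correlations}\label{s4}

We fix $x\in V$ and omit it from $\zeta$, $Z$, $v$ and $w$. Let
\[
\kappa=\frac\alpha{2\alpha+1}=1-2\E U^2,\qquad D(t)=\sum_{\{y,z\}}c(y,z)\,\E\big(\zeta_t(y)-\zeta_t(z)\big)^2 .
\]

\subsection{The equation for the covariance}
The next lemma holds on every network.

\begin{lemma}\label{lem:duhamel}
We have $\E\zeta_t=P_t\delta_x$ and
\begin{equation}\label{energy}
v'(t)\le-\kappa D(t)\le-2\kappa\lambda v(t).
\end{equation}
Moreover, for $0\le s\le t$,
\begin{equation}\label{duhamel}
w(s,t)\le\int_s^tu(t-t')D(t')\,dt',\qquad \E(Z_t-Z_s)^2\le\frac{v(s)}\kappa .
\end{equation}
\end{lemma}

\begin{proof}
At a ring of $\{y,z\}$ the vector $\zeta$ jumps by
\[
\big(\zeta(y)-\zeta(z)\big)\,j_{yz},\qquad j_{yz}=(U-1)\delta_y+U\delta_z .
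\]
Since $\E U=1/2$, its drift is $\Delta\zeta$, which gives the mean. Next, $\E\|\bar j_{yz}\|^2\le\E\|j_{yz}\|^2=1-\kappa$ and $2\E\ip{\zeta_t}{\Delta\zeta_t}=-D(t)$. Therefore $v'\le-D+(1-\kappa)D$. The definition of $\lambda$ gives $D\ge2\lambda v$, and \eqref{energy} follows.

For $t\ge s$, let $\varphi_t$ be the covariance matrix of the centred vector $\zeta_t-P_{t-s}\zeta_s$. The drift of this vector is $\Delta$ applied to it, and it has the same jumps as $\zeta_t$. Thus $\varphi_s=0$ and
\[
\partial_t\varphi_t=\Delta\varphi_t+\varphi_t\Delta+g_t,\qquad
g_t=\sum_{\{y,z\}}c(y,z)\,\E\big(\zeta_t(y)-\zeta_t(z)\big)^2\,\E\big[j_{yz}j_{yz}^\top\big].
\]
This is the heat equation of two independent walks, with a source on the diagonal and on the edges. Duhamel's principle yields $\varphi_t=\int_s^tP_{t-t'}\,g_{t'}\,P_{t-t'}\,dt'$. Projecting on vectors of zero sum and taking the trace,
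\[
w(s,t)=\int_s^t\sum_{\{y,z\}}c(y,z)\,\E\big(\zeta_{t'}(y)-\zeta_{t'}(z)\big)^2\,\E\|\bar P_{t-t'}j_{yz}\|^2\,dt' .
\]
The triangle inequality gives $\|\bar P_{t-t'}j_{yz}\|^2\le u(t-t')$, which proves the first bound in \eqref{duhamel}. Summing all entries of $\varphi_t$ gives $\E(Z_t-Z_s)^2=\E(2U-1)^2\int_s^tD$. By \eqref{energy} this is at most $v(s)/\kappa$.
\end{proof}

\subsection{Closing the equation}
The source $D$ is unknown, but it can be absorbed when the local time is small.

\begin{lemma}\label{lem:absorb}
Let $\beta,T>0$ satisfy $\sigma:=\sigma(\beta,T)\le\kappa/2$. Then, for $0<s\le T$,
\[
v(s)\le\frac{C\sigma}{e^{\beta s}-1},\qquad
\beta\int_s^Te^{\beta t}w(s,t)\,dt\le C\sigma\big(e^{\beta s}v(s)+\sigma\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal I=\beta\int_0^Te^{\beta t}v(t)\,dt$ and $0\le s\le T$. By \eqref{energy} and integration by parts,
\[
\kappa\int_s^Te^{\beta t}D(t)\,dt\le e^{\beta s}v(s)+\mathcal I .
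\]
Together with \eqref{duhamel} and Fubini's theorem, this gives
\begin{equation}\label{laplace}
\beta\int_s^Te^{\beta t}w(s,t)\,dt\le\sigma\int_s^Te^{\beta t}D(t)\,dt\le\frac\sigma\kappa\big(e^{\beta s}v(s)+\mathcal I\big).
\end{equation}
Now $v(t)=u_x(t)+w(0,t)$ and $v(0)\le1$. Taking $s=0$ in \eqref{laplace}, we get $\mathcal I\le\sigma+\frac\sigma\kappa(1+\mathcal I)$, and hence $\mathcal I\le C\sigma$. The second claim follows from \eqref{laplace}. The first follows from $(e^{\beta s}-1)v(s)\le\mathcal I$, which holds because $v$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Take $\eps,\beta,T$ from Proposition~\ref{prop:local}. For large $n$, Lemma~\ref{lem:absorb} applies with $\sigma\le C\eps$. At $s=\sqrt\eps$ it gives
\[
v(s)\le C\sqrt\eps\qquad\text{and}\qquad\int_s^Te^{\beta t}w(s,t)\,dt\le C\eps^{3/2}.
\]
For $t\in I_r\subset[s,T]$ we have $e^{\beta t}\ge\eps n^2/C$, and $\eps n^2\to\infty$. This proves the third estimate. The second is the first bound of Lemma~\ref{lem:absorb} at time $t$.
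\end{proof}

\subsection{Comments on the assumption}\label{ss:comments}
Theorem~\ref{thm:main} fails without \eqref{hyp}. Take the complete graph with $c=2/n$, for which $\lambda=1$ and $t_*\le\log n$. Start with all the energy at one vertex, and at each ring involving the current vertex move to the endpoint which receives the larger share. Such rings occur at rate less than $2$. At each of them the energy of the current vertex is multiplied by at least $\max(U,1-U)$.

As $\alpha\to0$ we have $\E\log\max(U,1-U)\to0$. So for small fixed $\alpha$, by the law of large numbers, some vertex has energy at least $n^{-1/4}$ at time $2\log n$, with probability tending to one. By \eqref{A1} below, this event has vanishing probability under $\pi$. Hence $\dd(2t_*)\to1$.

\section{Proof of the cutoff}\label{s5}

We first compare the process with a stationary copy and prove Theorem~\ref{thm:general}. We then refine the comparison to get both bounds in Theorem~\ref{thm:main}.

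\subsection{The associated stationary process}
Fix $t\ge0$ and $\eta\in\Omega$. Let $\gamma_0$ have law $\pi$, independently of the clocks and marks, and let $\gamma=\gamma_0M_t$. Define
\begin{equation}\label{theta}
\theta_x(y)=\frac{M_t(x,y)}{\gamma(y)},\qquad\theta=\sum_x\eta(x)\theta_x,\qquad\text{so that}\quad\eta_t=\gamma\,\theta .
\end{equation}

\begin{lemma}\label{lem:reversal}
The vector $\gamma$ has law $\pi$. On the same probability space there is a copy of the family $(\zeta^x_{t'}:x\in V,\ t'\le t)$, independent of $\gamma$, such that
\begin{equation}\label{bayes}
\theta_x=\frac{\zeta^x_t}{\ip\gamma{\zeta^x_t}}\qquad\text{and}\qquad\ip\gamma{\zeta_t^x}=\gamma_0(x)\qquad\text{for all }x\in V .
\end{equation}
\end{lemma}

\begin{proof}
Condition on the clocks and write $\gamma^{j}=\gamma_0K_1\cdots K_j$. If the $j$-th ring is at $\{y,z\}$ and has mark $U_j$, put
\[
\hat U_j=\frac{\gamma^{j-1}(y)}{\gamma^{j-1}(y)+\gamma^{j-1}(z)} .
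\]
Under $\pi$ such a ratio has law $\mathrm{Beta}(\alpha,\alpha)$, and it is independent of its denominator and of the remaining coordinates. The map $(\gamma^{j-1},U_j)\mapsto(\gamma^j,\hat U_j)$ exchanges this ratio with the mark, so it preserves $\pi\otimes\mathrm{Beta}(\alpha,\alpha)$. By induction, $\gamma=\gamma^J$ has law $\pi$ and $\hat U_1,\dots,\hat U_J$ are independent Beta variables, independent of $\gamma$.

Build the matrices $\hat K_j$, and from them the hidden process, with the marks $\hat U_j$. We have
\[
\diag(\gamma^{j-1})\,K_j=\hat K_j^\top\diag(\gamma^j).
\]
Indeed, for $a,b\in\{y,z\}$ the $(a,b)$ entry of each side is $\gamma^{j-1}(a)\gamma^j(b)/(\gamma^j(y)+\gamma^j(z))$, and the other entries clearly agree. Iterating, we get $\gamma_0(x)M_t(x,y)=\zeta^x_t(y)\gamma(y)$. Summing over $y$ gives the second identity in \eqref{bayes}, and the first follows.
\end{proof}

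From now on $\zeta$ denotes this copy.

\subsection{A change of variables}
When $\min\theta>0$, let
\[
q=\sum_x\eta(x)\sum_y\gamma(y)\frac{(\theta_x(y)-\theta(y))^2}{\theta(y)},\qquad R=(1-q)_+\prod_y\theta(y)^\alpha .
\]
When $\min\theta=0$, let $R=0$.

\begin{proposition}\label{prop:jac}
We have $\dd_\eta(t)\le\E(1-R)_+$.
\end{proposition}

\begin{proof}
Condition on $\zeta$. By \eqref{theta} and \eqref{bayes}, $\eta_t=F(\gamma)$ for a smooth map $F$ from the interior of $\Omega$ to $\Omega$, and $\gamma$ still has law $\pi$. Fix $o\in V$ and use the coordinates $(\gamma(y))_{y\ne o}$ on $\Omega$. Write $\gamma=e^\psi/\sum_ye^{\psi(y)}$, where $\psi(o)=0$. The function
\[
\Phi(\psi)=\sum_x\eta(x)\log\ip{e^\psi}{\zeta^x_t}
\]
is convex. Its gradient is $\xi:=F(\gamma)=\sum_x\eta(x)m_x$, where $m_x=\gamma\theta_x$ is a probability vector. Its Hessian is $B-B'$, where
\[
B=\diag(\xi)-\xi\xi^\top,\qquad B'=\sum_x\eta(x)(m_x-\xi)(m_x-\xi)^\top,
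\]
and the row and column $o$ are deleted.

Let $A=\{\gamma:R>0\}$, which is open. On $A$ all coordinates of $\xi$ are positive, and
\[
\det B=\prod_{y\in V}\xi(y),\qquad B^{-1}=\diag(1/\xi)+\frac{\mathbf 1\mathbf 1^\top}{\xi(o)} .
\]
Since $m_x-\xi$ has zero sum,
\[
\tr(B^{-1}B')=\sum_x\eta(x)\sum_{y\in V}\frac{(m_x(y)-\xi(y))^2}{\xi(y)}=q<1 .
\]
The matrix $B'$ is positive semidefinite. Hence $B-B'$ is positive definite on $A$, with determinant at least $(1-q)\prod_y\xi(y)$. The map $\psi\mapsto\gamma$ is a diffeomorphism with Jacobian $\prod_{y\in V}\gamma(y)$. So the Jacobian of $F$ on $A$ is at least $(1-q)\prod_y\theta(y)$.

Moreover, $F$ is injective on $A$. Indeed, if a convex function has the same gradient at two distinct points, then it is affine between them, and its Hessian at these points is degenerate.

The ratio of the densities of $\pi$ at $F(\gamma)$ and at $\gamma$ is $\prod_y\theta(y)^{\alpha-1}$. The change of variables formula now gives, for every Borel set $E\subset\Omega$,
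\[
\pi(E)\ge\pi\big(E\cap F(A)\big)\ge\int_{F^{-1}(E)}R\,d\pi .
\]
Therefore $\pi(F^{-1}(E))-\pi(E)\le\int(1-R)_+\,d\pi$. Averaging over $\zeta$ concludes the proof.
\end{proof}

\subsection{The general upper bound}
The denominator in \eqref{bayes} can be very small, and its inverse is not integrable for $\alpha\le1$. We remove it by size-biasing. Let
\[
S_x=\sum_y(\theta_x(y)-1),\qquad S=\sum_x\eta(x)S_x,\qquad W=\sum_x\eta(x)\|\theta_x-1\|^2,
\]
and let $\mathcal G$ be the event that $|\theta_x(y)-1|\le n$ for all $x$ and $y$. By \eqref{bayes},
\begin{equation}\label{centred}
\gamma_0(x)(\theta_x-1)=\bar\zeta^x_t-\ip\gamma{\bar\zeta^x_t},\qquad\gamma_0(x)S_x=-n\ip\gamma{\bar\zeta_t^x}.
\end{equation}

\begin{lemma}\label{lem:bias}
Let $\Xi=n^2\max_xv_x(t)$. For every $x\in V$,
\[
\Pb(\mathcal G^c)\le\frac{C\Xi}n,\qquad\E\big[\|\theta_x-1\|^2\,\mathbf 1_{\mathcal G}\big]\le C\Xi,\qquad\E\big[(S_x)_-^2\big]\le C\Xi .
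\]
\end{lemma}

\begin{proof}
From \eqref{centred}, the independence of $\gamma$ and $\zeta$, and \eqref{A2}, we get
\[
\E\big[\gamma_0(x)^2\|\theta_x-1\|^2\big]\le2v_x(t),\qquad\E\big[\gamma_0(x)^2S_x^2\big]\le v_x(t)/\alpha .
\]
Take the variable $b$ of Lemma~\ref{lem:A}(iii), independent of $(\gamma_0,M_t)$. Let $\theta'$ and $S'$ be defined as $\theta_x$ and $S_x$, with the same matrix $M_t$ but with $\gamma_0$ replaced by $(\gamma_0+b\delta_x)/(1+b)$. As $M_t$ is independent of $\gamma_0$, this replacement tilts the law by $\gamma_0(x)^2/\E\gamma_0(x)^2$. Since $\E\gamma_0(x)^2\ge n^{-2}$,
\begin{equation}\label{tilted}
\E\|\theta'-1\|^2\le2\Xi,\qquad\E(S')^2\le\Xi/\alpha .
\end{equation}
On the other hand, \eqref{theta} gives $\theta'=(1+b)\theta_x/(1+b\theta_x)$. Hence
\[
\theta'-1=\frac{\theta_x-1}{1+b\theta_x},\qquad(\theta_x-1)-(1+b)(\theta'-1)=\frac{b(\theta_x-1)^2}{1+b\theta_x}\ge0 .
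\]
On the event $\{b\le1/n\}$ it follows that
\[
\min\{|\theta_x(y)-1|,n\}\le3|\theta'(y)-1|\qquad\text{and}\qquad(S_x)_-\le2|S'| .
\]
This event is independent of $\theta_x$ and has probability at least $1/C$. So \eqref{tilted} gives the third claim, and also
\[
\E\sum_y\min\{(\theta_x(y)-1)^2,n^2\}\le C\Xi .
\]
The last bound implies the second claim. By Markov's inequality and a union bound over $x$, it also implies the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The second inequality follows from \eqref{energy}. For the first we may assume that $\Xi\le1$. By convexity, $\|\theta-1\|^2\le W$. Also $\sum_x\eta(x)(\theta_x-\theta)^2\le\sum_x\eta(x)(\theta_x-1)^2$, so
\begin{equation}\label{q}
q\le2W\|\gamma\|_\infty\qquad\text{whenever }\min\theta\ge1/2 .
\end{equation}
If $W\le1/4$, then $\min\theta\ge1/2$ and $q\le2W\le1/2$. In this case the inequality $\log(1+a)\ge a-a^2$, valid for $a\ge-1/2$, gives $\log R\ge\alpha S-(\alpha+4)W$. Using $1-R\le-\log R$, and $1\le4W$ when $W>1/4$, we obtain in all cases
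\[
(1-R)_+\le\mathbf 1_{\mathcal G^c}+\alpha S_-+(\alpha+8)W\mathbf 1_{\mathcal G}.
\]
By Lemma~\ref{lem:bias}, the right side has mean at most $C\sqrt\Xi$. Proposition~\ref{prop:jac} concludes the proof.
\end{proof}

\subsection{Approximation inside the window}
Assume now \eqref{hyp}, with $\lambda=1$. Fix $r\in\R$, put $t_0=t_*+r$, and take $\eps$ and $s=\sqrt\eps$ from Theorem~\ref{thm:corr}. Let $\eta\in\Omega$ be arbitrary, depending on the network. By that theorem, each of the intervals $[t_0-\eps^{1/4},t_0]$ and $[t_0,t_0+\eps^{1/4}]$ contains a time $t$ such that
\begin{equation}\label{good}
n^2\sum_x\eta(x)w_x(s,t)\le C\eps^{1/4}.
\end{equation}
Fix such a time, and note that $\Xi\le C$. Define
\[
H_x=\frac{n\bar P_{t-s}\zeta^x_s}{Z^x_s},\qquad H=\sum_x\eta(x)H_x .
\]
These vectors have zero sum and are independent of $\gamma$. They are convex combinations of the vectors $n\bar P_{t-s}\delta_z$, $z\in V$. By \eqref{sup} and \eqref{limits}, $H$ and all the $H_x$ satisfy the deterministic bounds
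\begin{equation}\label{H}
\|H\|\le n\sqrt{u(t-s)}\to e^{-r},\qquad\|H\|_\infty\le n\,u\Big(\frac{t-s}2\Big)\to0 .
\end{equation}

\begin{lemma}\label{lem:approx}
In probability,
\[
\|\theta-1-H\|\to0\qquad\text{and}\qquad\big(S+n\ip\gamma H\big)_-\to0 .
\]
Moreover, if $X$ is an independent vertex of law $\eta$, then $1/Z_s^X$ is tight.
\end{lemma}

\begin{proof}
Write $\zeta$ and $Z$ for $\zeta^X$ and $Z^X$, and let $Y=n\gamma_0(X)$. By Lemma~\ref{lem:A}(i), $1/Y$ is tight. By \eqref{bayes}, $Y=Z_t+n\ip\gamma{\bar\zeta_t}$. Thus \eqref{duhamel}, \eqref{A2} and Theorem~\ref{thm:corr} give
\[
\E(Y-Z_s)^2\le C\max_x\big(v_x(s)+v_x(t)\big)\to0 .
\]
Hence $Z_s/Y\to1$ in probability, and $1/Z_s$ is tight.

Write $n\bar\zeta_t=Z_sH_X+\omega$. The vector $\omega$ has zero sum and is independent of $\gamma$, and $\E\|\omega\|^2\to0$ by \eqref{good}. The identities \eqref{centred} become
\[
\theta_X-1=\frac{Z_s}YH_X+\frac\omega Y-\frac{n\ip\gamma{\bar\zeta_t}}Y\,\mathbf 1,\qquad
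S_X=-\frac{Z_s}Y\,n\ip\gamma{H_X}-\frac{n\ip\gamma\omega}Y .
\]
By \eqref{A2}, we have $\E\|n\ip\gamma{\bar\zeta_t}\mathbf 1\|^2\le C\Xi/n\to0$ and $\E(n\ip\gamma\omega)^2\to0$, while $n\ip\gamma{H_X}$ is bounded in $L^2$. Consequently, the variables
\[
\|\theta_X-1-H_X\|\,\mathbf 1_{\mathcal G}\qquad\text{and}\qquad\big(S_X+n\ip\gamma{H_X}\big)_-
\]
tend to zero in probability. They are bounded in $L^2$ by Lemma~\ref{lem:bias} and \eqref{H}, so they tend to zero in $L^1$. It remains to average over $X$, using the convexity of the norm and of the negative part, and to recall that $\Pb(\mathcal G^c)\to0$.
\end{proof}

\subsection{The upper bound}
Let $N$ be a standard Gaussian variable. For $m\ge0$, the total variation distance between the laws of $N$ and $N+m$ is
\begin{equation}\label{gauss}
\E\big(1-e^{mN-m^2/2}\big)_+=\Pb(|N|\le m/2)=\erf\big(m/\sqrt8\big).
\end{equation}

Choose $\eta$ with $\dd_\eta(t_0)\ge\dd(t_0)-1/n$, and then $t\in[t_0-\eps^{1/4},t_0]$ satisfying \eqref{good}. By Lemma~\ref{lem:approx} and \eqref{H}, $\|\theta-1\|_\infty\to0$ and $\|\theta-1\|^2-\|H\|^2\to0$ in probability. The variable $W$ is tight by Lemma~\ref{lem:bias}, and $\|\gamma\|_\infty\to0$ in probability by \eqref{A1}. So \eqref{q} gives $q\to0$ in probability. Expanding the logarithm to second order and using Lemma~\ref{lem:approx} again,
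\[
\log R=\alpha S-\frac\alpha2\|H\|^2+o_{\Pb}(1)\ge-\alpha n\ip\gamma H-\frac\alpha2\|H\|^2-o_{\Pb}(1),
\]
where $o_{\Pb}(1)$ tends to zero in probability. The function $a\mapsto(1-e^a)_+$ is bounded, Lipschitz and nonincreasing, and $H$ is independent of $\gamma$. Proposition~\ref{prop:jac} therefore gives
\[
\dd_\eta(t_0)\le\dd_\eta(t)\le\sup_f\E\Big(1-\exp\Big\{-\alpha n\ip\gamma f-\frac\alpha2\|f\|^2\Big\}\Big)_++o(1).
\]
The supremum is over deterministic vectors $f$ of zero sum which satisfy the bounds \eqref{H}. Any sequence of such vectors has a subsequence along which $\|f\|\to m\le e^{-r}$. Along it, the expectation converges to $\erf(m\sqrt{\alpha/8})$, by Lemma~\ref{lem:A}(ii) and \eqref{gauss}. Hence
\begin{equation}\label{upper}
\limsup_{n\to\infty}\dd(t_0)\le\erf\big(\sqrt{\alpha/8}\,e^{-r}\big).
\end{equation}

\subsection{The lower bound}
Choose $x$ with $u_x(t_0)=u(t_0)$. Take $\eta=\delta_x$, and $t\in[t_0,t_0+\eps^{1/4}]$ satisfying \eqref{good}. Let
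\[
f=\frac{\bar P_{t_0}\delta_x}{\sqrt{u(t_0)}} .
\]
Then $f$ has zero sum and $\|f\|=1$. By \eqref{sup} and \eqref{limits}, $\|f\|_\infty\to0$.

We claim that $\ip fH\to e^{-r}$ in probability. Put $\delta=(t-t_0)/2$. By log-convexity of $u_x$ and the choice of $x$,
\[
u(t_0)\ge u_x(t_0+\delta)\ge\frac{u(t_0)^2}{u(t_0-\delta)} .
\]
Thus, by \eqref{limits},
\[
n\ip f{\bar P_t\delta_x}=\frac{n\,u_x(t_0+\delta)}{\sqrt{u(t_0)}}\longrightarrow e^{-r}.
\]
The variable $Z_s^x\big(n\sqrt{u(t-s)}-\ip fH\big)$ is nonnegative by \eqref{H}. Since $\E\zeta_s^x=P_s\delta_x$, its mean is $n\sqrt{u(t-s)}-n\ip f{\bar P_t\delta_x}$, which tends to zero. The claim follows because $1/Z_s^x$ is tight.

Now $\eta_t=\gamma\theta$ gives
\[
n\ip{\eta_t}f=n\ip\gamma f+\ip fH+n\ip\gamma{\overline{fH}}+\ip{n\gamma f}{\theta-1-H}.
\]
By Lemma~\ref{lem:A}(ii), the first term converges in law to $N/\sqrt\alpha$. The third has second moment at most $\|f\|_\infty^2\,\E\|H\|^2/\alpha\to0$, by \eqref{A2}. The fourth tends to zero in probability, by Lemma~\ref{lem:approx} and the bound $\E\|n\gamma f\|^2\le C$, which follows from \eqref{A1}.

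So $n\ip{\eta_t}f$ converges in law to $e^{-r}+N/\sqrt\alpha$, whereas under $\pi$ the same statistic converges to $N/\sqrt\alpha$. Testing the event that it exceeds $e^{-r}/2$, we obtain
\[
\liminf_{n\to\infty}\dd(t_0)\ge\liminf_{n\to\infty}\dd_\eta(t)\ge\Pb\big(|N|\le\sqrt\alpha\,e^{-r}/2\big)=\erf\big(\sqrt{\alpha/8}\,e^{-r}\big).
\]
Together with \eqref{upper} and the bounds on $t_*$ in Lemma~\ref{lem:u}, this proves Theorem~\ref{thm:main}. \qed

\subsection{Kac's walk}
\begin{proof}[Proof of Corollary~\ref{cor:kac}]
A uniform rotation of two coordinates splits the sum of their squares according to a $\mathrm{Beta}(\frac12,\frac12)$ variable, and gives them fresh independent uniform signs. Hence the squared coordinates follow the KMP model with $\alpha=1/2$. Under the uniform measure on the sphere they have law $\pi$, and the signs are uniform and independent of them.

By projection, the distance of Kac's walk at time $t$ is at least $\dd(t)$. Conversely, resample the signs at the vertices which had no ring in $[0,t]$. After this all signs are uniform and independent of the squares. So the distance is at most $\dd(t)+\sum_xe^{-c(x)t}$, where $c(x)=\sum_yc(x,y)$. For $t\ge2\tau$,
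\[
e^{-c(x)t/2}\le p_t(x,x)\le\frac1n+u(t/2)\le\frac2n,
\]
so the sum is at most $4/n$. The result follows from Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Auxiliary results on the Dirichlet distribution}

We gather the standard facts used above. If $\gamma$ has law $\pi$, then $\E\gamma(x)=1/n$ and $\mathrm{Cov}(\gamma(x),\gamma(y))=(\mathbf 1_{x=y}-1/n)/(n(n\alpha+1))$. Consequently,
\begin{equation}\label{A1}
\frac1{n^2}\le\E\gamma(x)^2\le\frac{1+1/\alpha}{n^2},
\end{equation}
and, for every $f\in\R^V$,
\begin{equation}\label{A2}
\E\ip\gamma{\bar f}^2=\frac{\|\bar f\|^2}{n(n\alpha+1)}\le\frac{\|f\|^2}{\alpha n^2}.
\end{equation}

\begin{lemma}\label{lem:A}
Let $\gamma$ have law $\pi$ and let $x\in V$.
\begin{enumerate}
\item[(i)] As $n\to\infty$, $n\gamma(x)$ converges in law to a strictly positive random variable.
\item[(ii)] Suppose that $n\to\infty$ and that $f$ has zero sum, with $\|f\|\to m<\infty$ and $\|f\|_\infty\to0$. Then $n\ip\gamma f$ converges in law to a centred Gaussian of variance $m^2/\alpha$.
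\item[(iii)] There is a positive random variable $b$, independent of $\gamma$, such that $\Pb(b\le1/n)\ge1/C$ and the law of $(\gamma+b\delta_x)/(1+b)$ has density $\gamma(x)^2/\E\gamma(x)^2$ with respect to $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma=G/\Sigma$, where the $G(y)$ are independent $\mathrm{Gamma}(\alpha)$ variables and $\Sigma$ is their sum. Then $\Sigma$ is independent of $\gamma$, and $\Sigma/n\to\alpha$ in probability. This gives (i). Item (ii) follows from Lyapunov's central limit theorem applied to $\sum_yf(y)(G(y)-\alpha)$.

For (iii), take an independent $\mathrm{Gamma}(2)$ variable $G'$ and let $b=G'/\Sigma$. Then $(\gamma+b\delta_x)/(1+b)=(G+G'\delta_x)/(\Sigma+G')$ is a Dirichlet vector whose parameter at $x$ is $\alpha+2$, which gives the stated density. Finally,
\[
\Pb(b\le1/n)\ge\Pb(G'\le\alpha/2)\,\Pb(\Sigma\ge n\alpha/2),
\]
and the last factor is bounded below uniformly in $n$ by the Paley--Zygmund inequality.
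\end{proof}

\end{document}
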